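\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\EH}{EH}
\DeclareMathOperator{\Yam}{Yam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bV}{\mathbf V}
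\newcommand{\bS}{\mathbf S}
\newcommand{\eps}{\varepsilon}

\title{The Einstein-Hilbert functional of a singularity\\ and the CR Yamabe invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
A compact strictly pseudoconvex CR manifold of dimension at least five bounds a normal Stein space. We prove that its CR Yamabe constant is bounded above by an algebraic Einstein-Hilbert functional, defined on the ideals of finite colength of this space. No symmetry is assumed. The infimum of the algebraic functional is an invariant of normal isolated singularities. It recovers Chi Li's normalized volume at klt points, and the Boucksom-de Fernex-Favre volume at all other $\Q$-Gorenstein points. We then compute CR Yamabe invariants in every odd dimension at least five. A Heisenberg nilmanifold carries no CR structure of positive Tanaka-Webster scalar curvature. On the canonical circle bundle of a compact quotient of an irreducible bounded symmetric domain, the standard structure has the largest Yamabe constant among all CR structures. Both statements extend to manifolds mapping to these with non-zero degree, and we determine the cases of equality.

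\tableofcontents

\section{Introduction}

This paper asks how large the Tanaka-Webster scalar curvature of a compact manifold can be made when both the contact form and the CR structure vary. We show that it is constrained by the birational geometry of the singularities that the manifold encloses. All CR structures below are integrable and strictly pseudoconvex, and all CR manifolds are compact and connected.

The Riemannian form of the question has a long history. A torus has no metric of positive scalar curvature \cite{SY,GL}. A K\"ahler-Einstein surface of negative curvature has the largest Yamabe constant among all conformal classes on its four-manifold \cite{LeBrun}, and Schoen conjectured the same for hyperbolic manifolds \cite{Schoen}. The CR Yamabe constant was introduced by Jerison and Lee \cite{JL}, who showed that it is at most that of the sphere. Its supremum over the CR structures on a contact manifold is the \emph{CR Yamabe invariant}, studied by Dietrich \cite{Dietrich} and by Sung and Takeuchi \cite{ST}. Examples bound this supremum from below. Upper bounds are harder, and we know of no earlier CR manifold whose invariant was shown to be non-positive.

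Our starting point is the work of Lahdili, Legendre and Scarpa \cite{LLS1,LLS2}. On the circle bundle of a polarized manifold, they bound the Yamabe constants of the circle-invariant CR structures by the limits of the Einstein-Hilbert functional along test configurations. They also suggest that these limits belong to an extension of the normalized volume of \cite{Li} beyond Fano cones. We construct such an extension for every normal isolated singularity, and we prove the bound for every fillable CR structure. This generality is what gives access to the CR Yamabe invariant.

\subsection{The CR Yamabe constant and the Stein filling}

Let $N$ be a CR manifold of dimension $2n+1$. For a compatible contact form $\theta$ with Tanaka-Webster scalar curvature $\Scal(\theta)$, set
\[
 \EH(\theta)=\frac1{2\pi n}\,
 \frac{\int_N\Scal(\theta)\,\theta\wedge(d\theta)^n}{\big(\int_N\theta\wedge(d\theta)^n\big)^{\frac n{n+1}}},
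 \qquad \Yam(N)=\inf_\theta\EH(\theta).
\]
The standard sphere has $\Yam=n+1$. If $N$ is the unit circle bundle of $L^{-1}$, for a positively curved line bundle $L\to M$, the connection form satisfies
\begin{equation}\label{eq:circle}
 \EH(\theta)=-\frac{K_M\cdot L^{n-1}}{(L^n)^{n/(n+1)}}.
\end{equation}

We call $N$ \emph{fillable} if it is the smooth boundary of a relatively compact strictly pseudoconvex domain $X$ in a normal Stein space. The \emph{filling} $X$ is then unique and has finitely many singular points. Every $N$ is fillable when $n\ge2$ \cite{BdM,HL,Ohsawa}.

A \emph{model} of $X$ is a resolution $\pi:Y\to X$, obtained by blowing up an ideal with finite non-empty zero set, whose reduced exceptional divisor $E=\sum E_j$ has simple normal crossings. For a real divisor $Z$ supported on $E$, define
\begin{equation}\label{eq:alg}
 \bV(Z)=Z\cdot(-Z)^n,\qquad \bS(Z)=(K_Y+E)\cdot(-Z)^n,\qquad
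 \EH(Z)=\frac{\bS(Z)}{\bV(Z)^{n/(n+1)}}.
\end{equation}
The intersection numbers make sense because $Z$ has compact support. We call $Z$ a \emph{test divisor} if $-Z$ is $\pi$-nef and $\bV(Z)>0$. For instance, a proper ideal of finite colength defines a test divisor on a suitable model, and $\bV$ is its multiplicity.

\begin{theorem}\label{thm:bound}
Let $N$ be a fillable CR manifold. For every test divisor $Z$ over its filling,
\[
 \Yam(N)\le\EH(Z).
\]
\end{theorem}

The blow-up of a smooth point gives $\Yam(N)\le n+1$, the inequality of Jerison and Lee. If $X$ contains the vertex of the cone over $(M,L)$, the zero section is a test divisor with value \eqref{eq:circle}. A contact form of constant non-positive curvature realizes the Yamabe constant (Lemma~\ref{lem:min}), so the theorem is sharp in the following sense.

\begin{corollary}\label{cor:csck}
Suppose that $c_1(L)$ contains a K\"ahler metric of constant non-positive scalar curvature. Its circle bundle maximizes $\Yam$ among all CR manifolds whose filling contains the cone singularity over $(M,L)$. The zero section minimizes $\EH$ among all test divisors over that singularity.
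\end{corollary}

\subsection{An extension of the normalized volume}

For a normal isolated singularity $(X,x)$ of dimension $n+1$, let $\EH(X,x)$ be the infimum of $\EH(Z)$ over the test divisors lying over $x$. Two local volumes are known in birational geometry. The normalized volume $\widehat\vol(X,x)$ of \cite{Li} is positive at klt points. The volume $\Vol(X,x)$ of \cite{Wahl,BdFF} is positive at $\Q$-Gorenstein points that are not log canonical. They turn out to be the positive and negative ranges of one invariant.

\begin{theorem}\label{thm:local}
Let $(X,x)$ be a normal isolated singularity of dimension $n+1\ge2$.
\begin{enumerate}[(i)]
\item If it is klt, then $\EH(X,x)=\widehat\vol(X,x)^{1/(n+1)}$.
\item If it is $\Q$-Gorenstein and not klt, then $\EH(X,x)=-\Vol(X,x)^{1/(n+1)}$.
\item In general, $\EH(X,x)\le0$ if some prime divisor over $x$ is not uniruled, and $\EH(X,x)<0$ if some prime divisor over $x$ is of general type.
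\end{enumerate}
\end{theorem}

\begin{corollary}
If a fillable CR manifold $N$ has a contact form of positive scalar curvature, then all exceptional divisors of every model of its filling $X$ are uniruled. Every $\Q$-Gorenstein point $x\in X$ is klt and satisfies $\widehat\vol(X,x)\ge\Yam(N)^{n+1}$.
\end{corollary}

\subsection{Non-positive CR Yamabe invariants}

The filling changes with the CR structure. We can nevertheless control all fillings at once in the following two cases, where $n=\dim_\C M\ge2$ and $L$ is ample.
\begin{enumerate}[(A)]
\item $M$ is an abelian variety.
\item $M$ is a smooth compact quotient of an irreducible bounded symmetric domain, and $K_M\equiv\beta L$ for some $\beta>0$.
\end{enumerate}
Give $L$ the Hermitian metric whose curvature is the flat, respectively locally symmetric, K\"ahler form. We call the unit circle bundle $N_0$ of $L^{-1}$ a \emph{standard} CR manifold. In case (A) it is a Heisenberg nilmanifold and $\Yam(N_0)=0$. In case (B), $\Yam(N_0)=-\beta(L^n)^{1/(n+1)}$.

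\begin{theorem}\label{thm:main}
Let $N_0$ be standard, of dimension $2n+1\ge5$. Let $N$ be a CR manifold of the same dimension with a continuous map $N\to N_0$ of degree $d\ne0$. Then
\begin{equation}\label{eq:main}
 \Yam(N)\le|d|^{\frac1{n+1}}\Yam(N_0).
\end{equation}
If equality holds, then $N$ is standard. Its base is an abelian variety in case \textup{(A)}, and a finite unramified cover of $M$ or of its complex conjugate in case \textup{(B)}.
\end{theorem}

\begin{corollary}
The CR Yamabe invariant of $N_0$ is $0$ in case \textup{(A)} and $-\beta(L^n)^{1/(n+1)}$ in case \textup{(B)}. The value is the same if the supremum is taken over all CR structures on the smooth manifold $N_0$. No connected sum of $N_0$ with another closed manifold carries a CR structure of positive Tanaka-Webster scalar curvature.
\end{corollary}

Case (A) is the CR counterpart of the theorem on tori. Case (B), which includes ball quotients, is the counterpart of Schoen's conjecture.

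\begin{remark}
Theorem~\ref{thm:main} fails in dimension three, even for fillable structures; see Example~\ref{ex:tube}. We do not know whether, for an arbitrary isolated singularity, $\EH(X,x)$ is the supremum of the Yamabe constants of the boundaries of its neighbourhoods.
\end{remark}

\paragraph{Relation to earlier work.}
The bounds of \cite{LLS1,LLS2}, and the toric theory of \cite{LST}, concern invariant CR structures inside a fixed cone. For a fixed CR structure, Leitner \cite{Leitner} obtained obstructions to positive curvature from twisted Kohn-Rossi cohomology. On the algebraic side, Ma and Smirnov \cite{MS} relate inequalities between colength and multiplicity to log canonicity.

The proof of Theorem~\ref{thm:bound} takes from \cite{LLS1,Inoue} the idea of integrating the total curvature along a Monge-Amp\`ere solution, so that an entropy term appears. The underlying sign goes back to Bedford and Burns \cite{BB}, and the use of non-degenerate approximations to Chen \cite{Chen}. What makes the argument work without symmetry is that Fefferman's volume form gives an exact inequality for the smooth approximations, even across their critical points. The Jacobian estimate in Proposition~\ref{prop:mass} is a local form of an idea of Trusiani \cite{Trusiani}. The variational step there follows the approach to the non-Archimedean Monge-Amp\`ere equation in \cite{BFJ15}. Lemma~\ref{lem:meridian} is modelled on obstructions to non-positive curvature on graph manifolds \cite{Leeb}.

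\subsection*{Plan of the paper}
Section~\ref{s:CR} fixes conventions and proves a pointwise inequality for Fefferman's volume form. Section~\ref{s:test} associates contact forms with a test divisor and proves Theorem~\ref{thm:bound}. Section~\ref{s:alg} is algebraic. It contains Theorem~\ref{thm:local} and a quantitative form of its last part. Section~\ref{s:rigid} combines these results with the theory of harmonic maps to prove Theorem~\ref{thm:main}. Throughout, $m=n+1$.

\section{The Einstein-Hilbert functional of a pseudoconvex boundary}\label{s:CR}

\subsection{Brief recap on the CR Yamabe problem}

We use $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. A volume form $\Omega$ on a complex manifold has Ricci form $\Ric(\Omega)=-dd^c\log\Omega$. Scalar curvatures and Laplacians are complex traces. With these conventions the form $d^c|z|^2$ on the unit sphere has scalar curvature $n(n+1)$.

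Write $\nu_\theta=\theta\wedge(d\theta)^n$, and let $d_b$ be the differential along $\ker\theta$. By \cite{JL}, there is a constant $b_n>0$ such that
\begin{equation}\label{eq:quot}
 2\pi n\EH(f^{2/n}\theta)
 =\frac{\int_N\big(b_n|d_bf|^2+\Scal(\theta)f^2\big)\nu_\theta}{\|f\|^2_{L^{2+2/n}}}.
\end{equation}
When $\Yam(N)<n+1$, the infimum is attained by a smooth form of constant curvature \cite{JL}. Dropping the gradient term and applying H\"older's inequality gives the following standard fact.

\begin{lemma}\label{lem:min}
If $\Scal(\theta)$ is a non-positive constant, then $\Yam(N)=\EH(\theta)$.
\end{lemma}

\subsection{Fefferman's volume form and its curvature}

Let $u\le0$ be a smooth strictly plurisubharmonic function on an $m$-dimensional complex manifold with boundary. Suppose that $N=\{u=0\}$ is a boundary component along which $du\ne0$. Put
\[
 \omega=dd^cu,\qquad P=|\partial u|^2_\omega,\qquad\theta=d^cu|_N.
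\]
Fefferman's determinant of $u$ defines the volume form
\begin{equation}\label{eq:J}
 J_u=(P-u)\,\omega^m=m\,du\wedge d^cu\wedge\omega^n-u\,\omega^m.
\end{equation}
It is smooth and positive everywhere, including at the critical points of $u$. Li and Luk \cite{LL} showed that the Tanaka-Webster Ricci form of $\theta$ is the restriction of $\Ric(J_u)+(n+1)P^{-1}\omega$ to $\ker\theta$. Taking the trace and integrating,
\begin{equation}\label{eq:LL}
 \frac1n\int_N\Scal(\theta)\,\nu_\theta
 =\int_Nd^cu\wedge\Ric(J_u)\wedge\omega^{n-1}+m\int_NP^{-1}\nu_\theta.
\end{equation}

\begin{lemma}\label{lem:bochner}
If $\Ric(\omega)\le0$, then $\Ric(J_u)\wedge\omega^n\le0$.
\end{lemma}

\begin{proof}
Let $Q=P-u$, and let $u_{;jk}$ be the $(2,0)$-part of the covariant Hessian of $u$. The $(1,1)$-part is the metric itself, so $\Delta u=m$. Differentiating $P$ and using the Bochner formula,
\[
 \partial_kQ=u_{;jk}u^j,\qquad \Delta Q=|u_{;jk}|^2+\Ric_{j\bar k}u^ju^{\bar k}.
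\]
Thus $|\partial Q|^2\le P|u_{;jk}|^2\le Q|u_{;jk}|^2$. Since $\Ric(\omega)\le0$, each of its eigenvalues is at least $\Scal(\omega)$. Hence
\[
 \Delta\log Q\ge\frac{\Ric_{j\bar k}u^ju^{\bar k}}Q\ge\frac PQ\Scal(\omega)\ge\Scal(\omega).
\]
It follows that $\tr_\omega\Ric(J_u)=\Scal(\omega)-\Delta\log Q\le0$.
\end{proof}

\begin{example}\label{ex:tube}
For $u=|\mathrm{Im}\,z|^2-1$ on $\C^m$ one has $P=2|\mathrm{Im}\,z|^2$, and the Li-Luk formula gives $\Scal(\theta)=n^2/2$. Thin Grauert tubes around a closed real analytic Riemannian manifold converge to this model after rescaling, so their boundaries have positive curvature. For a hyperbolic surface the boundary is diffeomorphic to the circle bundle of $K^{-1}$. This is why Theorem~\ref{thm:main} requires $n\ge2$.
\end{example}

\section{The Einstein-Hilbert functional and test divisors}\label{s:test}

\subsection{Test divisors and their contact forms}\label{ss:forms}

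Every model carries an effective exceptional divisor $Z_0$ with $-Z_0$ relatively ample. The numbers \eqref{eq:alg} are continuous in $Z$. To prove Theorem~\ref{thm:bound} we may therefore assume that $Z$ is rational and $-Z$ is $\pi$-ample. All coefficients of $Z$ are then positive.

Choose a Hermitian metric on $\cO(Z)$ with negative curvature near $E$. Cut off $\log|s_Z|^2$ away from $E$, and add a large multiple of a strictly plurisubharmonic defining function of $X$. This gives a function $\rho\le0$, smooth off $E$ and defining $N$, such that
\begin{equation}\label{eq:PL}
 dd^c\rho=\omega_0+2\pi[Z]
\end{equation}
for a K\"ahler form $\omega_0$ on $Y\cup N$. Cover $E$ by finitely many coordinate polydiscs of radius one, each relatively compact in a chart where $E=\{z_1\cdots z_p=0\}$ and
\begin{equation}\label{eq:chart}
 \rho=\sum_{i\le p}a_i\log|z_i|^2+\text{smooth function},\qquad a_i>0.
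\end{equation}
In particular $\rho$ has no critical points near $E$. For large $T$ set
\[
 D_T=\{-T\le\rho\le0\},\qquad N_T=\{\rho=-T\}.
\]
Level sets are oriented as boundaries of sublevel sets, so $\partial D_T=N-N_T$. The maximum principle shows that $D_T$ is connected.

For a large constant $b$, the volume form $\Omega=e^{b\rho}\omega_0^m$ has $\Ric(\Omega)\le0$ on $D_T$. Consider the Dirichlet problem
\begin{equation}\label{eq:MA}
 (dd^cu)^m=\eps\,\Omega\ \text{ on }D_T,\qquad u=\rho\ \text{ on }\partial D_T.
\end{equation}
On a compact K\"ahler manifold with arbitrary smooth boundary, such a problem has a smooth strictly plurisubharmonic solution whenever it has a smooth strictly plurisubharmonic subsolution with the same boundary values \cite{Guan,Boucksom}. For small $\eps>0$ the function $\rho$ is a subsolution. We obtain a solution $u=u_{T,\eps}$ with $\rho\le u\le0$. The form $\omega=dd^cu$ has $\Ric(\omega)=\Ric(\Omega)\le0$.

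We will test the Yamabe constant on $\theta=d^cu|_N$, letting first $\eps\to0$ and then $T\to\infty$. In this section, $C$ denotes constants independent of $T$ and $\eps$. The symbol $o_\eps(1)$ denotes terms that tend to zero with $\eps$ for fixed $T$.

\subsection{Estimates independent of the depth}

Along $\partial D_T$ write $du=\lambda\,d\rho$.

\begin{lemma}\label{lem:est}
We have $0\le u-\rho\le C$. Moreover $1\le\lambda\le C$ on $N_T$, and $c_T\le\lambda\le1$ on $N$, where $c_T>0$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
Extend $u$ by $-T$ on $\{\rho\le-T\}$. Since $u\ge-T$, the extension is plurisubharmonic on $Y$. In a chart \eqref{eq:chart}, for $t\in\R^p_{\le0}$, let $h(t)$ be the supremum of $u$ over
\[
 \{\log|z_i|^2\le t_i\text{ for }i\le p,\quad|z_i|\le1\text{ for }i>p\}.
\]
The function $h$ is convex and $h(0)\le0$. If $C_0$ bounds the smooth term in \eqref{eq:chart}, then $h(t)=-T$ when $a\cdot t\le-T-C_0$. Convexity along rays from the origin gives
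\[
 h(t)\le\frac T{T+C_0}\,a\cdot t\le a\cdot t+C_0
 \qquad\text{when }a\cdot t\ge-T-C_0.
\]
So $u\le\rho+2C_0$ on the part of $D_T$ covered by the polydiscs. Elsewhere $\rho\ge-C$ and $u\le0$.

The inequality $u\ge\rho$ gives $\lambda\ge1$ on $N_T$ and $\lambda\le1$ on $N$. The function $u$ lies below the $\omega_0$-harmonic function with the same boundary values. Hopf's lemma then gives $\lambda\ge c_T$ on $N$.

At a point of $N_T$, some coordinate $z_i$ with $i\le p$ is exponentially small in $T$. Replace it by $z_ie^\zeta$, with $|\zeta|\le1$. On the resulting disc,
\[
 \rho=-T+2a_i\,\mathrm{Re}\,\zeta+O(e^{-T/C})
\]
in the $C^2$ norm. The subharmonic function $u+T$ therefore lies between $0$ and $C$, and vanishes on a disc $|\zeta-\zeta_0|\le\frac14$ whose boundary passes through $0$. On the annulus $\frac14\le|\zeta-\zeta_0|\le\frac12$ it is at most $C\log(4|\zeta-\zeta_0|)$. Differentiating at $\zeta=0$ gives $\lambda\le C$.
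\end{proof}

Along $\partial D_T$ the Levi form of $u$ is $\lambda$ times that of $\rho$. Put $\nu=d^cu\wedge\omega^n$ and $\nu_0=d^c\rho\wedge\omega_0^n$, viewed as measures on the level sets. On $\partial D_T$ we then have
\begin{equation}\label{eq:bdry}
 \nu=\lambda^m\nu_0,\qquad
 J_u=m\lambda^{m+1}\,d\rho\wedge d^c\rho\wedge\omega_0^n-\eps u\,\Omega.
\end{equation}

We will use one integration by parts several times. Let $v$ be locally constant on $\partial D_T$, and let $\Theta$ be a closed $(n-1,n-1)$-form. For every smooth $\psi$, two applications of Stokes' theorem give
\begin{equation}\label{eq:ibp}
\begin{split}
 \int_{D_T}dd^c\psi\wedge dv\wedge d^cv\wedge\Theta
 &=\int_{D_T}d\psi\wedge d^cv\wedge dd^cv\wedge\Theta\\
 &=\int_{\partial D_T}\psi\,d^cv\wedge dd^cv\wedge\Theta-\int_{D_T}\psi\,(dd^cv)^2\wedge\Theta.
\end{split}
\end{equation}
The first step has no boundary term because $dv$ restricts to zero on $\partial D_T$.

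Let $W=|s_E|^{-2}\omega_0^m$, for a smooth Hermitian metric on $\cO(E)$. Its Ricci form extends to a smooth form $\alpha$ on $Y\cup N$, in the class $-2\pi c_1(K_Y+E)$. By \eqref{eq:chart},
\begin{equation}\label{eq:log}
 d\rho\wedge d^c\rho\wedge\omega_0^n\le CW.
\end{equation}
Define
\[
 \cE(v)=\int_{D_T}dv\wedge d^cv\wedge(dd^cv)^n,\qquad
 \cE_\alpha(v)=\int_{D_T}dv\wedge d^cv\wedge\alpha\wedge(dd^cv)^{n-1}.
\]

\begin{lemma}\label{lem:energy}
As $T\to\infty$, uniformly in the admissible values of $\eps$,
\[
 T^{-1}\cE(u)\to(2\pi)^m\bV(Z),\qquad T^{-1}\cE_\alpha(u)\to(2\pi)^m\bS(Z).
\]
\end{lemma}

\begin{proof}
For a smooth closed $(n,n)$-form $\Xi$ on $Y$, equation \eqref{eq:PL} gives
\[
 \lim_{t\to-\infty}\int_{\{\rho=t\}}d^c\rho\wedge\Xi=2\pi\int_Z\Xi.
\]
Taking $\Xi=\omega_0^n$ and $\Xi=\alpha\wedge\omega_0^{n-1}$, and averaging over $t\in[-T,0]$, proves the lemma with $\rho$ in place of $u$.

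Let $u_s=\rho+s(u-\rho)$ for $0\le s\le1$. Since $u-\rho$ vanishes on the boundary, \eqref{eq:ibp} gives
\begin{align*}
 \frac d{ds}\cE(u_s)&=-(n+2)\int_{D_T}(u-\rho)(dd^cu_s)^m,\\
 \frac d{ds}\cE_\alpha(u_s)&=-(n+1)\int_{D_T}(u-\rho)\,\alpha\wedge(dd^cu_s)^n.
\end{align*}
Put $\lambda_s=1-s+s\lambda$. For $0\le k\le m$, Stokes' theorem and Lemma~\ref{lem:est} yield
\[
 \int_{D_T}(dd^cu_s)^k\wedge\omega_0^{m-k}
 =\int_N\lambda_s^k\nu_0-\int_{N_T}\lambda_s^k\nu_0\le\int_N\nu_0.
\]
As $|u-\rho|\le C$ and $\pm\alpha\le C\omega_0$, both derivatives are bounded independently of $T$ and $\eps$.
\end{proof}

\subsection{The Einstein-Hilbert functional near the exceptional divisor}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
For a closed $(n,n)$-form $\Xi$ on $D_T$,
\begin{equation}\label{eq:stokes}
 T\int_Nd^cu\wedge\Xi=\int_{D_T}du\wedge d^cu\wedge\Xi+\int_{D_T}(u+T)\,\omega\wedge\Xi.
\end{equation}
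With $\Xi=\omega^n$ and equation \eqref{eq:MA}, this reads
\begin{equation}\label{eq:vol}
 T\int_N\nu=\cE(u)+o_\eps(1).
\end{equation}

Now take $\Xi=\Ric(J_u)\wedge\omega^{n-1}$. The last term of \eqref{eq:stokes} is non-positive by Lemma~\ref{lem:bochner}. Write $J_u=e^\psi W$, so that $\Ric(J_u)=\alpha-dd^c\psi$. By \eqref{eq:ibp},
\begin{equation}\label{eq:action}
 T\int_Nd^cu\wedge\Ric(J_u)\wedge\omega^{n-1}
 \le\cE_\alpha(u)-\int_N\psi\,\nu+\int_{N_T}\psi\,\nu+\int_{D_T}\psi\,\omega^m.
\end{equation}
We bound the last three terms from above.
\begin{itemize}
\item On $N$, formula \eqref{eq:bdry} gives $\psi=(m+1)\log\lambda+O(1)$ and $\nu=\lambda^m\nu_0$, with $0<\lambda\le1$. So $-\int_N\psi\,\nu\le C$.
\item On $N_T$, formulas \eqref{eq:bdry} and \eqref{eq:log} and the bound $\lambda\le C$ give $\psi\le C$ once $\eps$ is small. The mass of $\nu$ on $N_T$ is at most $\int_N\nu_0$. So $\int_{N_T}\psi\,\nu\le C$.
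\item Since $\psi\le e^\psi$, the interior term is at most $\eps\sup_{D_T}(\Omega/W)\int_{D_T}J_u$. By \eqref{eq:J}, $\int_{D_T}J_u=m\cE(u)+o_\eps(1)$, which is bounded for fixed $T$. So this term is at most $o_\eps(1)$.
\end{itemize}
Finally, on $N$ we have $P^{-1}=\eps\Omega/J_u$. This tends to zero uniformly with $\eps$, because $\lambda\ge c_T$. Combining \eqref{eq:LL} and \eqref{eq:action},
\begin{equation}\label{eq:scal}
 \frac1n\int_N\Scal(\theta)\,\nu_\theta\le\frac{\cE_\alpha(u)+C}T+o_\eps(1).
\end{equation}
Choose $\eps=\eps(T)$ so small that the errors in \eqref{eq:vol} and \eqref{eq:scal} tend to zero as $T\to\infty$. Lemma~\ref{lem:energy} gives
\[
 \Yam(N)\le\limsup_{T\to\infty}\EH(\theta)
 \le\frac{(2\pi)^m\bS(Z)}{2\pi\big((2\pi)^m\bV(Z)\big)^{n/m}}=\EH(Z).\qedhere
\]
\end{proof}

Negative contributions from different points add up, in the following way.

\begin{corollary}\label{cor:sum}
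Suppose that $\EH(X,x)\le-v_x^{1/m}<0$ for every $x$ in a non-empty finite subset of $X$. Then $\Yam(N)\le-(\sum_xv_x)^{1/m}$.
\end{corollary}

\begin{proof}
Let $\delta>0$. Choose a test divisor $Z_x$ over each $x$ with $\EH(Z_x)\le-(1-\delta)v_x^{1/m}$, and rescale it so that $\bV(Z_x)=v_x$. Then $\bS(Z_x)\le-(1-\delta)v_x$. Apply Theorem~\ref{thm:bound} to $\sum Z_x$ and let $\delta\to0$.
\end{proof}

\section{The Einstein-Hilbert functional of an isolated singularity}\label{s:alg}

In this section $(X,x)$ is a normal isolated singularity of dimension $m$. By \cite{Artin} we may regard it as a point of a projective variety $\bar X$ that is smooth elsewhere. A model $Y$ then extends to a smooth projective variety $\bar Y$.

By the projection formula, $\bV(Z)$ and $\bS(Z)$ do not change when $Z$ is pulled back to a higher model. We omit pull-backs from the notation, and we identify prime divisors with their strict transforms. The \emph{mass} of a test divisor $Z$ along a prime exceptional divisor $F$ is
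\[
 \mu_F(Z)=F\cdot(-Z)^n\ge0.
\]
Thus $\bV(Z)=\sum_F\ord_F(Z)\mu_F(Z)$. We write $A_{Y,E}(F)$ for the log discrepancy of $F$ with respect to the pair $(Y,E)$.

\subsection{Test divisors with prescribed masses}

We recall some facts about a big divisor $B$ and a prime divisor $F$ on $\bar Y$, from \cite[Theorems A and B]{BFJ09} and \cite[Theorems B and C]{ELMNP}. The volume is of class $C^1$ on the big cone. Its derivative at $B$ in the direction $F$ is $m\vol_{\bar Y|F}(B)$, where the restricted volume satisfies $\vol_{\bar Y|F}(B)\le\vol(B|_F)$. Suppose that $B$ is rational, and let $kB_k$ be the free part of $|kB|$ on a resolution of its base ideal. Along sufficiently divisible $k$, we have $B_k^m\to\vol(B)$. If $\vol_{\bar Y|F}(B)>0$, then also $B_k^n\cdot F\to\vol_{\bar Y|F}(B)$.

\begin{proposition}\label{prop:mass}
Fix a model $Y$ with exceptional divisor $E=\sum E_j$, and positive numbers $\mu=(\mu_j)$. There exist a divisor $D=\sum d_jE_j$ with all $d_j>0$, and test divisors $Z_k$ on higher models, with the following properties.
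\begin{enumerate}[(a)]
\item $\vol(-D|_{E_j})\ge\mu_j$ for all $j$. For a constant $C$ depending only on $Y$, we have $|D|^n\le C|\mu|$ and $\sum d_j\mu_j\ge C^{-1}|\mu|^{m/n}$.
\item $\ord_{E_j}(Z_k)\to d_j$ and $\mu_{E_j}(Z_k)\to\mu_j$.
\item Summing over the exceptional primes $F$ other than the $E_j$,
\[
 \sum_F\big(\ord_F(Z_k)+\ord_F(E)+A_{Y,E}(F)\big)\mu_F(Z_k)\to0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of $D$.} For an effective exceptional divisor $D$, put
\[
 \fa_k=\pi_*\cO_Y(-\lceil kD\rceil),\qquad
 \Phi(D)=\lim_{k\to\infty}\frac{m!}{k^m}\dim(\cO_{X,x}/\fa_k).
\]
Choose an integral exceptional $Z_0\ge D$, and an ample divisor $H$ on $\bar X$, such that $H-Z_0$ is ample on $\bar Y$. For large $k$ the divisor $k(H-Z_0)$ is free, and $H^0(\bar X,kH)$ surjects onto $\cO_{X,x}/\pi_*\cO_Y(-kZ_0)$. Hence the limit exists and
\[
 \Phi(D)=H^m-\vol(H-D).
\]
Moreover the sections of $kH$ that lie in $\fa_k$ generate $\fa_k\cO_{\bar Y}(kH)$.

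So $\Phi$ is homogeneous of degree $m$ and of class $C^1$, with $\partial\Phi/\partial d_j=m\vol_{\bar Y|E_j}(H-D)$. By Izumi's theorem \cite{Rees}, the valuations $\ord_{E_j}$ on $\cO_{X,x}$ are bounded by constant multiples of each other. Thus, for some $c>0$, raising every coefficient of $D$ to at least $c|D|$ does not change $\Phi(D)$. In particular $\Phi(D)\ge c'|D|^m$ for some $c'>0$.

It follows that $\sum d_j\mu_j-\Phi(D)/m$ has a maximum on the cone of effective exceptional divisors. The maximum is positive, and it is attained at a point where all $d_j>0$. There we have
\[
 \vol_{\bar Y|E_j}(H-D)=\mu_j,\qquad\Phi(D)=\sum d_j\mu_j,
\]
the second equality by Euler's identity. This gives $\mu_j\le\vol(-D|_{E_j})\le C|D|^n$ and $c'|D|^m\le\sum d_j\mu_j\le C|D||\mu|$, which imply (a).

\emph{Convergence of the masses.} We first suppose that $D$ is rational. Define $Z_k$ by $\fa_k\cO_{Y_k}=\cO_{Y_k}(-kZ_k)$ on a model $Y_k$ over $Y$. The free part of $|k(H-D)|$ is $k(H-Z_k)$. The facts recalled above give
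\[
 \bV(Z_k)\to\sum d_j\mu_j,\qquad\mu_{E_j}(Z_k)\to\mu_j.
\]
Since $Z_k\ge D$, the components $E_j$ already account for the whole limit of $\bV(Z_k)$. This proves (b), and shows that $\sum_F\ord_F(Z_k)\mu_F(Z_k)\to0$, the sum being over the other primes. Also $\ord_F(Z_k)\ge(\min_jd_j)\ord_F(E)$. To prove (c) it remains to show that
\begin{equation}\label{eq:disc}
 A_{Y,E}(F)\le C\ord_F(E)\qquad\text{whenever }\mu_F(Z_k)>0,
\end{equation}
with $C$ depending only on $Y$.

\emph{The discrepancy bound.} Positivity of the mass means that the map to projective space given by generators of $\fa_k$ is generically finite on $F$. So there are $f_0,\dots,f_n\in\fa_k$, each of order $b=\ord_F(\fa_k)$ along $F$, whose ratios $f_i/f_0$ restrict to a transcendence basis of $\C(F)$. The form $d\log f_0\wedge\dots\wedge d\log f_n$ then has a pole of order exactly one along $F$. Let $\eta$ generate $K_Y+E$ at the generic point of the centre of $F$ on $Y$, and write $df_0\wedge\dots\wedge df_n=g\eta$. Comparing orders,
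\[
 \ord_F(g)+A_{Y,E}(F)=mb.
\]
Work over an affine neighbourhood of $x$. Let $\xi_0,\dots,\xi_n$ be global vector fields on $Y$ tangent to every $E_j$. They preserve $\fa_k$, so
\[
 g\,\eta(\xi_0,\dots,\xi_n)=\det(\xi_if_l)\in\fa_k^m.
\]
Hence $A_{Y,E}(F)\le\ord_F\eta(\xi_0,\dots,\xi_n)$. Such vector fields generate the tangent bundle away from $E$, because $\pi_*T_Y(-\log E)$ is coherent and the base is affine. The functions $\eta(\xi_0,\dots,\xi_n)$ therefore generate an ideal containing $\cO_Y(-CE)$ for some $C$. This proves \eqref{eq:disc}.

If $D$ is not rational, apply this construction to rational divisors converging to $D$. Their restricted volumes converge to the $\mu_j$, and a diagonal sequence has the required properties.
\end{proof}

We record three consequences of (b) and (c). In the last one, $G$ is any exceptional divisor on a fixed model over $Y$.
\begin{equation}\label{eq:limits}
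\begin{gathered}
 \bV(Z_k)\to\sum d_j\mu_j,\qquad \bS(Z_k)-(K_Y+E)\cdot(-Z_k)^n\to0,\\
 G\cdot(-Z_k)^n\to\sum\ord_{E_j}(G)\,\mu_j.
\end{gathered}
\end{equation}

\subsection{Comparison with the local volumes}

\begin{proof}[Proof of Theorem~\ref{thm:local}\,(i) and (ii)]
When $K_X$ is $\Q$-Cartier, $K_Y+E=\pi^*K_X+\sum A_X(E_j)E_j$, where $A_X$ is the log discrepancy. Therefore
\begin{equation}\label{eq:SA}
 \bS(Z)=\sum_jA_X(E_j)\,\mu_{E_j}(Z).
\end{equation}

Suppose that $x$ is klt. By \cite{Liu}, $\widehat\vol(X,x)$ is the infimum of $\lct(\fa)^me(\fa)$ over the $\mathfrak m_x$-primary ideals. By \cite{LX}, it is also the infimum of $A_X(F)^m\,F\cdot(-F)^n$ over Koll\'ar components $F$. Such an $F$ is the only exceptional divisor of a birational morphism for which $-F$ is $\Q$-Cartier and ample.

Multiples of divisors of ideals are dense among the test divisors on a model. For the divisor $Z$ of $\fa$, the inequality $A_X\ge\lct(\fa)\ord(\fa)$ and \eqref{eq:SA} give $\EH(Z)\ge\lct(\fa)e(\fa)^{1/m}$. On the other hand, the pull-back of a Koll\'ar component $F$ has all its mass on $F$, so its value is $A_X(F)(F\cdot(-F)^n)^{1/m}$. This proves (i).

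Suppose that $x$ is log canonical but not klt, so that $\Vol(X,x)=0$. Then $\bS\ge0$ by \eqref{eq:SA}. Choose a model with $A_X(E_1)=0$ and apply Proposition~\ref{prop:mass} with $\mu=(1,\delta,\dots,\delta)$. By \eqref{eq:limits}, the limit of $\bS(Z_k)$ is $O(\delta)$, while that of $\bV(Z_k)$ is bounded below independently of $\delta$. So $\EH(X,x)=0$.

Suppose finally that $x$ is not log canonical. By \cite{OX} there is a birational morphism $q:X'\to X$, with reduced exceptional divisor $E'$, such that $(X',E')$ is log canonical and $K_{X'}+E'$ is $q$-ample. Write $K_{X'}+E'=q^*K_X-Z_c$. Then $Z_c$ is a test divisor and $\Vol(X,x)=\bV(Z_c)$ \cite{Zhang}. On a model over $X'$ we have $K_Y+E\equiv-Z_c+G$ over $X$, with $G$ effective and exceptional over $X'$. The Teissier inequality for mixed multiplicities \cite{RS} gives
\[
 \bS(Z)\ge-Z_c\cdot(-Z)^n\ge-\bV(Z_c)^{1/m}\,\bV(Z)^{n/m}.
\]
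Both inequalities are equalities for $Z=Z_c$. This proves (ii).
\end{proof}

\subsection{Exceptional divisors that are not uniruled}

We now drop the $\Q$-Gorenstein assumption. The next result contains Theorem~\ref{thm:local}\,(iii).

\begin{proposition}\label{prop:neg}
Fix a model of $(X,x)$ and put $\kappa_j=\vol(K_{E_j})$.
\begin{enumerate}[(a)]
\item If some $E_j$ is not uniruled, then $\EH(X,x)\le0$.
\item If some $\kappa_j$ is positive, then $\EH(X,x)<0$. Moreover, if $G=\sum g_jE_j$ is a real divisor with $\vol(\pm G|_{E_j})\le\kappa_j$ for all $j$ and both signs, then
\[
 \EH(X,x)\le-\Big(\sum_j|g_j|\kappa_j\Big)^{1/m}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take $X$ affine. Fix an exceptional divisor $Z_0$ with $-Z_0$ ample, a rational $\eps>0$, and a general effective $B\sim_\Q-\eps Z_0$. As $B$ is ample, $E+B$ is $\Q$-linearly equivalent to a big klt boundary. By \cite{BCHM}, the $(K_Y+E+B)$-minimal model program with scaling over $X$ ends with a minimal model $Y'$. On a model dominating $Y$ and $Y'$,
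\begin{equation}\label{eq:zar}
 K_Y+E-\eps Z_0\sim_\Q P_\eps+F_\eps.
\end{equation}
Here $P_\eps$ is the pull-back of the nef divisor $K_{Y'}+E'+B'$. The divisor $F_\eps$ is effective, lies over $x$, and is exceptional over $Y'$.

The program contracts only uniruled divisors. Suppose that $E_j$ is not uniruled. It then survives on $Y'$, so $\ord_{E_j}F_\eps=0$. By adjunction, the restriction of $K_{Y'}+E'+B'$ to its normalization is the canonical divisor plus an effective divisor. Hence $P_\eps^n\cdot E_j\ge\kappa_j$. The last inequality also holds for uniruled $E_j$, because then $\kappa_j=0$.

Take $D$ and $Z_k$ from Proposition~\ref{prop:mass}. On each exceptional prime, both $P_\eps$ and $-Z_k$ are nef. The Khovanskii-Teissier inequality gives
\[
 P_\eps\cdot(-Z_k)^n=-P_\eps\cdot(-Z_k)^{n-1}\cdot Z_k
 \le-\sum_j\ord_{E_j}(Z_k)\,\kappa_j^{\frac1n}\,\mu_{E_j}(Z_k)^{\frac{n-1}n}.
\]
Together with \eqref{eq:limits} and \eqref{eq:zar}, this yields
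\begin{equation}\label{eq:key}
 \EH(X,x)\le
 \frac{-\sum_jd_j\kappa_j^{\frac1n}\mu_j^{\frac{n-1}n}+\sum_j\ord_{E_j}(F_\eps+\eps Z_0)\,\mu_j}{\big(\sum_jd_j\mu_j\big)^{n/m}}.
\end{equation}
Note that $D$ depends on $\mu$ but not on $\eps$.

For (a), suppose that $E_1$ is not uniruled and take $\mu=(1,\delta,\dots,\delta)$. The numerator of \eqref{eq:key} is at most $C_\eps\delta+C\eps$, and the denominator is bounded below. Let $\delta\to0$ and then $\eps\to0$.

For (b), take $\mu_j=\kappa_j+\delta$. The numerator is at most $-\sum d_j\kappa_j+C_\eps\delta+C\eps$. By Proposition~\ref{prop:mass}\,(a), $D$ stays bounded as $\delta\to0$. Along a subsequence, $\sum d_j\mu_j$ and $\sum d_j\kappa_j$ tend to the same limit $v>0$. So $\EH(X,x)\le-v^{1/m}$.

It remains to show that $|g_j|\le d_j$ for all $j$. We may assume $G\ne0$. Let $t=\max_j|g_j|/d_j$. After replacing $G$ by $-G$ if necessary, we have $g_i=td_i$ for some $i$. The divisor $tD-G$ is effective and does not contain $E_i$. Therefore
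\[
 \kappa_i\ge\vol(-G|_{E_i})\ge\vol(-tD|_{E_i})\ge t^n(\kappa_i+\delta),
\]
which forces $t<1$.
\end{proof}

\section{The CR Yamabe invariant of locally symmetric circle bundles}\label{s:rigid}

Let $N_0\to M$ be standard, and let $\varphi:N\to N_0$ have degree $d\ne0$. Since $n\ge2$, the manifold $N$ has a filling $X$. Fix a model $Y$, a function $\rho$ as in \S\ref{ss:forms}, and a large $T$. For each point $x$ that is blown up, let $E_x$ be the fibre over $x$, and let $Y_x$ be the component of $\{\rho\le-T\}$ containing it. Then $Y_x$ deformation retracts onto $E_x$, and $Y_x\setminus E_x$ deformation retracts onto the link $N_x=\partial Y_x$.

\subsection{From the boundary to the exceptional divisor}

Perturb $\rho$ to a strictly plurisubharmonic Morse function on $D_T$. Its critical points have index at most $m$. So $D_T$ is obtained from $N$, up to homotopy, by attaching cells of dimension at least $m\ge3$. The manifold $N_0$ is aspherical, and hence $\varphi$ extends to $D_T$. If $d_x$ is the degree of the extension on $N_x$, then
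\begin{equation}\label{eq:degsum}
 d=\sum_xd_x.
\end{equation}

\begin{lemma}\label{lem:meridian}
Every homomorphism $\pi_1(Y_x\setminus E_x)\to\pi_1(M)$ factors through $\pi_1(Y_x)$.
\end{lemma}

\begin{proof}
The manifold $M$ is compact and has non-positive sectional curvature. Each $g\ne1$ in $\pi_1(M)$ therefore has translation length $\ell(g)>0$ on the universal cover. Its centralizer acts by translations along the axes of $g$. This gives a real character $\tau_g$ of the centralizer, with $\tau_g(g)=\ell(g)$ and $|\tau_g(h)|\le\ell(h)$ \cite[II.6]{BH}.

Let $\ell_j$ be the translation length of the image of a meridian of $E_j\subset E_x$, and put $\Lambda=\sum\ell_jE_j$. The meridians normally generate the kernel of the surjection onto $\pi_1(Y_x)$. So it suffices to show that $\Lambda=0$.

Choose $Z=\sum z_jE_j$ over $x$ with $-Z$ relatively very ample. Let $C_j\subset E_j$ be the curve cut out by $n-1$ general members of $|-Z|$. Remove from it the points $p$ where it meets other components of $E_x$. The normal circle bundle of $E_j$ over the punctured curve maps to $Y_x\setminus E_x$. Its fibre $\gamma_j$ is central in its fundamental group. In its first homology group we have the relation
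\[
 (E_j\cdot C_j)\,\gamma_j+\sum_p\gamma_p=0,
\]
where $\gamma_p$ is a meridian of the other component through $p$.

If $\ell_j>0$, apply to this relation the character associated with the image of $\gamma_j$. We obtain
\[
 (E_j\cdot C_j)\ell_j\ge-\sum_{i\ne j}(E_i\cdot C_j)\ell_i,
\]
that is, $\Lambda\cdot C_j\ge0$. The same inequality is clear if $\ell_j=0$. Summing,
\[
 0\le\sum_jz_j\,\Lambda\cdot C_j=-\Lambda\cdot(-Z)^n=-\sum_j\ell_j\,E_j\cdot(-Z)^n.
\]
All the numbers $E_j\cdot(-Z)^n$ are positive, so $\Lambda=0$.
\end{proof}

\begin{lemma}\label{lem:degree}
There are a smooth map $f:Y_x\to M$ and an integral divisor $G=\sum g_jE_j$ supported on $E_x$ such that
\begin{equation}\label{eq:degree}
 f^*c_1(L)=-[G],\qquad d_x\,L^n=\sum_jg_j\,(f^*c_1(L))^n\cdot E_j.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:meridian} and the asphericity of $M$, the composite $N_x\to N_0\to M$ extends up to homotopy to a smooth map $f$ on $Y_x$. After a homotopy, $\varphi|_{N_x}$ is a smooth unit section of $f^*L^{-1}$. This section defines a relative first Chern class in
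\[
 H^2(Y_x,N_x;\mathbb Z)\simeq H_{2n}(E_x;\mathbb Z).
\]
The last group is freely generated by the $E_j$, and we let $G$ be the corresponding divisor. This gives the first identity.

Normalize the connection form $\eta$ of $N_0$ so that $d\eta=\omega_M$ represents $c_1(L)$. Pairing the relative class with $f^*\omega_M^n$ gives
\[
 \int_Gf^*\omega_M^n=\int_{N_x}\varphi^*(\eta\wedge\omega_M^n)-\int_{Y_x}f^*\omega_M^{n+1}=d_x\,L^n.\qedhere
\]
\end{proof}

\subsection{Harmonic maps and the upper bound}

\begin{lemma}\label{lem:siu}
In case \textup{(B)}, let $F$ be a smooth projective $n$-fold, let $f:F\to M$ be continuous, and put $w=f^*c_1(K_M)$. Then $w$ has type $(1,1)$, and
\[
 \vol(\pm w)\le\vol(K_F),\qquad|w^n|\le\vol(K_F).
\]
If $w^n\ne0$, then $f$ is homotopic to a holomorphic or antiholomorphic map.
\end{lemma}

\begin{proof}
By the Eells-Sampson theorem we may assume that $f$ is harmonic. Write the Cartan decomposition of the domain as $\mathfrak k\oplus\mathfrak p$. We use two results.
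\begin{itemize}
\item The image $df(T^{1,0}F)$ is an abelian subspace of $\mathfrak p\otimes\C$ at every point \cite{Sampson,CT}.
\item If $df$ has real rank $2n$ somewhere, then $f$ is holomorphic or antiholomorphic \cite{Siu1,Siu2}. This uses irreducibility and $n\ge2$.
\end{itemize}
The invariant K\"ahler form is $\omega_M(a,b)=\langle z,[a,b]\rangle$, for an element $z$ of the centre of $\mathfrak k$. So $f^*\omega_M$ has type $(1,1)$.

Suppose that $df$ never has rank $2n$. Then $w^n=0$. If $w$ or $-w$ were big, there would be a K\"ahler current $\pm f^*\omega_M+dd^c\psi$ with analytic singularities. At a maximum of $\psi$ the form $\pm f^*\omega_M$ would be positive definite, which is impossible. So $\vol(\pm w)=0$.

Otherwise $f$ is a surjective holomorphic map to $M$ or to its conjugate. One of $\pm w$ is then nef and big, and the other has volume zero. The ramification formula gives $|w^n|\le\vol(K_F)$.
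\end{proof}

\begin{proof}[Proof of inequality \eqref{eq:main}]
Let $x$ be a point with $d_x\ne0$. There is at least one, by \eqref{eq:degsum}.

In case (A), formula \eqref{eq:degree} shows that some $E_j$ maps to the torus $M$ with non-zero degree. So some product of $2n$ classes in $H^1(E_j,\C)$ is non-zero. By the Hodge decomposition, $E_j$ has $n$ holomorphic one-forms with non-zero wedge product. It is therefore not uniruled. Theorem~\ref{thm:bound} and Proposition~\ref{prop:neg}\,(a) give $\Yam(N)\le0$.

In case (B), the class $-\beta G$ equals $f^*c_1(K_M)$. By Lemma~\ref{lem:siu}, the divisor $\beta G$ satisfies the volume hypothesis of Proposition~\ref{prop:neg}\,(b). The same lemma and \eqref{eq:degree} give
\[
 \sum_j|\beta g_j|\,\kappa_j\ge\beta^m\sum_j|g_j|\,\big|(f^*c_1(L))^n\cdot E_j\big|\ge\beta^m|d_x|\,L^n>0.
\]
Hence $\EH(X,x)\le-(\beta^m|d_x|L^n)^{1/m}$. By Corollary~\ref{cor:sum} and \eqref{eq:degsum},
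\[
 \Yam(N)\le-\beta\Big(L^n\sum_x|d_x|\Big)^{1/m}\le|d|^{1/m}\Yam(N_0).\qedhere
\]
\end{proof}

\subsection{The case of equality}

Assume from now on that equality holds in \eqref{eq:main}. Then $\Yam(N)\le0$, so there is a minimizing contact form $\theta$ of volume one and constant curvature. Let $\xi$ be its Reeb field, and let $I$ be the complex structure.

\begin{lemma}\label{lem:sasaki}
The form $\theta$ is Sasakian.
\end{lemma}

\begin{proof}
We move $N$ inside the ambient Stein space. Choose a defining function $v$ with $d^cv|_N=\theta$. After adding to $v$ a smooth multiple of $v^2$, we may assume that $\xi$ lies in the kernel of $dd^cv$ along $N$. Extend $\xi$ so that $dv(\xi)=0$ and $d^cv(\xi)=1$. The flow of $I\xi$ maps $N$ to level sets of $v$. Pulling back their CR structures and the forms $d^cv$, we obtain a path $(I_t,\theta_t)$ on $N$. Cartan's formula and the integrability of $I$ give, at $t=0$,
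\[
 \dot\theta=0,\qquad\dot I=\mathcal L_{I\xi}I=I\circ\mathcal L_\xi I\quad\text{on }\ker\theta.
\]
For a fixed contact form, the gradient of the total scalar curvature with respect to the CR structure is a non-zero constant multiple of the torsion tensor $I\circ\mathcal L_\xi I$ \cite{ACMY}. Therefore
\begin{equation}\label{eq:var}
 \frac d{dt}\Big|_{t=0}\EH(\theta_t)=c\int_N|\mathcal L_\xi I|^2\,\nu_\theta,\qquad c\ne0.
\end{equation}

Rescale $\theta_t$ to have volume one, and let $R_t$ be its mean scalar curvature. Then $R_t\le C|t|$ and $|\Scal(\theta_t)-R_t|\le C|t|$. For $\|f\|_{L^{2+2/n}}=1$, the subelliptic Sobolev-Poincar\'e inequality gives
\[
 0\le1-\|f\|^2_{L^2}\le C\|d_bf\|^2_{L^2},\qquad
 \Big|\int_N(\Scal(\theta_t)-R_t)f^2\,\nu_{\theta_t}\Big|\le C|t|\,\|d_bf\|_{L^2}.
\]
Inserting these estimates in \eqref{eq:quot} shows that $\Yam(N,I_t)\ge\EH(\theta_t)-Ct^2$ for small $t$. Inequality \eqref{eq:main} applies to every $I_t$, so $\Yam(N,I_t)\le\EH(\theta)$. Hence the derivative \eqref{eq:var} vanishes, and $\mathcal L_\xi I=0$ on $\ker\theta$.
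\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
The closure of the Reeb flow is a compact torus. Choose a quasi-regular Reeb field $\xi'$ in its Lie algebra. By the structure theorem for Sasakian manifolds \cite{BG}, $N$ is the unit circle bundle of $L'^{-1}$, where $L'$ is an ample orbifold line bundle on a projective orbifold $M'$. The filling $X$ is the disc bundle with its zero section contracted to a point $x$.

Take a model dominating the disc bundle. Resolving quotient singularities does not change the fundamental group \cite{Kollar}. So the map $f$ of Lemma~\ref{lem:degree} can be chosen to factor through a continuous map $f':M'\to M$. By the negativity lemma, $G$ is then the pull-back of a multiple $g$ of the zero section. Formula \eqref{eq:degree} becomes
\[
 f'^*c_1(L)=g\,c_1(L'),\qquad d=g\deg f'.
\]
In particular $\deg f'\ne0$. As in the proof of \eqref{eq:main}, $M'$ is not uniruled. It follows that the torus acts trivially on $M'$, since a non-trivial action that lifts to $L'$ would cover $M'$ by rational curves. So $\xi$ is proportional to $\xi'$, and $d\theta$ defines a K\"ahler metric of constant scalar curvature on $M'$. Formula \eqref{eq:circle} holds for $\theta$, with $L'$ and the orbifold canonical class $K'$.

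In case (A), equality means that $K'\cdot L'^{n-1}=0$. There are $n$ holomorphic one-forms on $M'$ with non-zero wedge product, and this product cannot vanish anywhere in the orbifold charts. The forms are thus an invariant holomorphic coframe. So the isotropy groups are trivial and $M'$ is a complex torus. A scalar-flat K\"ahler metric on a torus is flat, so $N$ is standard.

In case (B), apply Lemma~\ref{lem:siu} to a resolution of $M'$, and conjugate $M$ if necessary. The resulting holomorphic map contracts the fibres of the resolution, because the pull-back of $c_1(L)$ vanishes on them. So we may take $f'$ holomorphic. Then $g>0$ and $f'$ is finite. Write $K'=f'^*K_M+R$, where $R\ge0$ is the ramification divisor in the orbifold charts. Using $g^nL'^n=(\deg f')L^n$, we find
\[
 \Yam(N)=\EH(\theta)=-\beta\,(|d|L^n)^{1/m}-\frac{R\cdot L'^{n-1}}{(L'^n)^{n/m}}.
\]
Equality in \eqref{eq:main} forces $R=0$. Thus $f'$ is locally biholomorphic in the charts, the isotropy groups are trivial, and $f'$ is an unramified cover. The metric on $M'$ has constant scalar curvature and lies in a positive multiple of the canonical class. It is therefore K\"ahler-Einstein. By uniqueness it is the locally symmetric metric up to scale, so $N$ is standard.
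\end{proof}

\end{document}
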